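# Low-lying zeros and Picard numbers of random hypersurfaces over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth hypersurface sections of degree $d\to\infty$ of a smooth projective variety over a fixed finite field. We show that their zeta zeros follow the Katz–Sarnak statistics for test functions of small Fourier support, and satisfy Selberg's central limit theorem at every mesoscopic scale. We deduce that smooth surfaces of degree $d$ in $\mathbb P^3_{\mathbb F_q}$ have bounded average Picard number. We also prove Lindner's conjecture that hypersurfaces without defect have density one. The method is a stratified closed point sieve which, on an $m$-dimensional variety, reaches points of degree $\asymp d^m$ rather than $\asymp d$.

## 1. Introduction

Fix a smooth, projective, geometrically connected $X\subset\mathbb P^n_{\mathbb F_q}$ of dimension $m\ge2$, and put $w=m-1$. Let $S_d$ be the space of forms of degree $d$ over $\mathbb F_q$. Let $\mathcal U_d$ be the set of $f\in S_d$ for which $X_f=X\cap V(f)$ is smooth of dimension $w$. We write $\langle\cdot\rangle$ for the average over $\mathcal U_d$.

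Cohomology is geometric and $\ell$-adic. For $f\in\mathcal U_d$, the vanishing cohomology $H^w(X_f)/H^w(X)$ has dimension $b=b(d)\sim(\deg X)d^m$. By Deligne, its Frobenius eigenvalues are $q^{w/2}e^{2\pi i\theta_j}$ with $\theta_1,\dots,\theta_b\in\mathbb R/\mathbb Z$. Put
$$T_k(f)=\sum_j e^{2\pi ik\theta_j}=T_{-k}(f).$$

### Previous results

Katz and Sarnak [KS1] proved that the angles of hypersurfaces have random matrix statistics if one first lets $q\to\infty$. Their philosophy [KS2] predicts the same statistics for fixed $q$. For fixed $q$, low-lying zero statistics with restricted support and central limit theorems are known for various families of bounded-degree covers of a fixed curve [FR, Ru, ERR, En, Xi, BCDGL].

For hypersurfaces, even plane curves, the best results I know concern $T_k$ with $k$ fixed. The distribution of $T_1$ is found in [BDFL, BK], and Howe [Ho, Theorem C] computes all limiting joint moments for fixed indices. These works use Poonen's closed point sieve [Po], whose interpolation step stops at points of degree about $d$. Interpolation does fail there: a closed point on a line imposes at most $d+1$ conditions, whatever its degree. To see individual zeros one needs $k\asymp d^m$.

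### New results

The following theorems hold for every $q$, in every characteristic, and are unconditional.

**Theorem A (bounded average rank).** *Let $\mu_\theta(f)=\#\{j:\theta_j=\theta\}$. For each $r\geq1$, the moment $\langle\mu_\theta^r\rangle$ is bounded uniformly in $d$ and $\theta$. In particular, if $m=3$, every moment of the Picard number of $X_f$ over $\mathbb F_q$ is bounded as $d\to\infty$.*

This is a Noether–Lefschetz theorem on average. Note that $b_2(X_f)$ grows like $d^3$.

For an even real Schwartz function $\phi$, put $\hat\phi(u)=\int\phi(x)e^{-2\pi iux}dx$ and
$$\phi_b(\theta)=\sum_{l\in\mathbb Z}\phi(b(\theta+l)),\qquad W_\phi=\sum_j\phi_b(\theta_j).$$

**Theorem B (Katz–Sarnak statistics).** *There are constants $\sigma_r=\sigma_r(X)>0$ with the following properties as $d\to\infty$.*

1. *If $\hat\phi_1,\dots,\hat\phi_r$ are supported in $(-\sigma_r,\sigma_r)$, then $\langle W_{\phi_1}\cdots W_{\phi_r}\rangle$ tends to the corresponding moment of a Gaussian vector with means $\hat\phi_i(0)+(-1)^w\phi_i(0)/2$ and covariances $2\int|u|\hat\phi_i(u)\hat\phi_j(u)\,du$.*
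2. *If $\hat\phi$ is supported in $(-\sigma_4,\sigma_4)$, then in mean square over $\mathcal U_d$,*
$$\frac1b\sum_{i\ne j}\phi_b(\theta_i-\theta_j)\longrightarrow\int\phi(x)\Big(1-\frac{\sin^2\pi x}{\pi^2x^2}\Big)dx .$$

The limits in (1) are those of the compact symplectic groups for $w$ odd and the orthogonal groups for $w$ even [HR]. The case $r=1$ is the one-level density.

**Theorem C (central limit theorem).** *Let $0<\beta=\beta(d)\le1/2$ with $b\beta\to\infty$. Let $\mathcal N$ be the number of $\theta_j$ in $[-\beta/2,\beta/2]$. Then*
$$\frac{\mathcal N-b\beta}{\sqrt{2\pi^{-2}\log(b\beta)}}$$
*converges in distribution to a standard Gaussian.*

A hypersurface $Y\subset\mathbb P^N$, $N\geq3$, has *defect* if $\dim H^i(Y)\ne\dim H^i(\mathbb P^N)$ for some $N\le i\le2N-2$. For odd $q$, Lindner [Li, Theorem 1.3] showed that hypersurfaces without defect have density at least $\zeta_{\mathbb P^N}(N+3)^{-1}$. He conjectured that the density is $1$.

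**Theorem D.** *The proportion of degree $d$ hypersurfaces in $\mathbb P^N_{\mathbb F_q}$ with defect is $O(q^{-\delta d})$ for some $\delta>0$.*

The constants $\sigma_r$ are small, and I do not prove the Katz–Sarnak prediction for unrestricted support. Theorem A does not bound the geometric Picard number.

### Method

Gunther [Gu] runs Poonen's sieve separately on strata where the number of conditions imposed by a point is constant, and balances that number against the size of the stratum. His strata are defined locally, by embedding dimension. We stratify globally, by the forms of degree $\epsilon d$ that vanish at a point.

Points of the open stratum impose independent conditions up to degree $\asymp d^m$ (§3). The smaller strata are very numerous, but their number is controlled by the number of conditions they impose (§4). This lets us prove that a random hypersurface satisfies a Lefschetz theorem on all of them at once (§5). They therefore contribute negligibly to $T_k$, and the sieve can be run on the open stratum (§6).

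## 2. Preliminaries

Schemes, forms and irreducibility are over $\mathbb F_q$ unless stated otherwise. The degree $d$ is large. Implied constants may depend on $X$, on the order of a moment, and on test functions.

We use the following results.

**(D)** Each Frobenius eigenvalue on $H^i_c$ of a variety is an algebraic integer. All its conjugates have the same absolute value $q^{v/2}$, for an integer $v\le i$ [De, §3.3].

**(K)** If $g_0,\dots,g_s$ have degree at most $a$, the compactly supported Betti numbers of $V(g_1,\dots,g_s)\setminus V(g_0)\subset\mathbb P^n$ have sum $O_{n,s}(a^{n+1})$. This follows from [Ka2] by excision.

**(P)** For uniform $f\in S_d$, the probability that $X_f$ fails to be smooth of dimension $w$ at some closed point of degree $>R$ is $O(d^mq^{-\min(R,d/q)})$. This is Poonen's high-degree estimate, in the form [BK, Lemma 2.6].

We also use the bound $\#Z(\mathbb F_{q^a})\le2(\deg Z)q^{a\dim Z}$ for equidimensional $Z\subset\mathbb P^n$.

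### The random model

A form $f$ has a jet $\xi_P\in\mathcal O_{X,P}/\mathfrak m_P^2$ at each closed point $P\in X$, obtained by dividing by $x_i^d$ for the first coordinate $x_i$ not vanishing at $P$. In the *model*, the $\xi_P$ are instead independent and uniform.

In either setting, let $\Sigma=\{P:\xi_P=0\}$. For constructible $A\subset X$ and $k\geq1$, put
$$D_k(A)=\sum_{P\in A,\ \deg P\mid k}\deg P\,\big(\mathbf 1_{\xi_P(P)=0}-q^{-k}\big),\qquad N_k=q^{-kw/2}D_k(X).$$
For a form $f$ we have $\Sigma=\emptyset$ exactly when $f\in\mathcal U_d$, and
$$D_k(A)=\#(A\cap V(f))(\mathbb F_{q^k})-q^{-k}\#A(\mathbb F_{q^k}).$$

Let $a_i=(-1)^i\operatorname{tr}(\mathrm{Frob}^k\mid H^i(X))$. For $f\in\mathcal U_d$, weak Lefschetz and duality give
$$D_k(X)=(-1)^wq^{kw/2}T_k+\sum_{i\le w}a_i-q^{-k}\sum_{i\le w+2}a_i .$$
Hard Lefschetz gives $a_w=q^{-k}a_{w+2}$. Hence
$$T_k=(-1)^wN_k+\gamma_k,\tag{1}$$
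where $\gamma_k=O(q^{-k/2})$ depends only on $X$ and $k$. We use (1) to define $T_k$ in the model.

In the model, the event $\Sigma=\emptyset$ has probability $\zeta_X(m+1)^{-1}>0$. Let $\mathbb E^*$ denote expectation conditioned on it. Our main technical result is the following.

**Theorem E.** *For each $r\geq1$ there are $c_r,\delta_r>0$ such that, for $s\le r$ and $1\le k_1,\dots,k_s\le c_rd^m$,*
$$\langle T_{k_1}\cdots T_{k_s}\rangle=\mathbb E^*[T_{k_1}\cdots T_{k_s}]+O(q^{-\delta_rd}).$$

Recall that a binomial variable $B$ satisfies
$$\|B-\mathbb EB\|_p\ll_p(1+\mathbb EB)^{1/2}.\tag{2}$$

**Lemma 1.** *Suppose $\#A(\mathbb F_{q^a})\le\Delta q^{aj}$ for all $a$, where $j,\Delta\ge1$. Then in the unconditioned model, $\|D_k(A)\|_p\ll_pk^2\Delta q^{k(j-1)/2}$.*

*Proof.* Let $\pi_a$ count the closed points of $A$ of degree $a$. Then $D_k(A)=\sum_{a\mid k}a(B_a-\pi_aq^{-k})$, where $B_a$ is binomial with mean $\pi_aq^{-a}\le\Delta q^{a(j-1)}$. The mean of $B_a-\pi_aq^{-k}$ is zero for $a=k$, and is at most $\Delta q^{k(j-1)/2}$ for $a\le k/2$. Now apply (2). ∎

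## 3. Conditions imposed by closed points

Let $Z\subset\mathbb P^n$ be closed and integral of dimension $j$, with Hilbert function $h_Z(t)=\dim S_t/I(Z)_t$. We use the standard inequalities
$$\binom{t+j}{j}\le h_Z(t)\le h_Z(t+1)\le(n+1)h_Z(t).$$

Call a finite subscheme $Y$ *$t$-free* if $S_t\to H^0(Y,\mathcal O_Y(t))$ is surjective. This property persists when $t$ increases. A scheme of length at most $t+1$ is $t$-free [Po, Lemma 2.1].

**Lemma 2.** *A disjoint union of $s$ subschemes that are $t$-free is $s(t+1)$-free.*

*Proof.* Extend scalars to $\overline{\mathbb F}_q$ and choose an affine chart containing the subschemes $Y_1,\dots,Y_s$. Every monomial of degree $t+1$ is congruent modulo $I(Y_i)$ to a polynomial of degree at most $t$. So $I(Y_i)$ is generated in degree at most $t+1$. A general $g_i\in I(Y_i)$ of degree at most $t+1$ is therefore invertible on every other $Y_l$.

The polynomials $u\prod_{l\ne i}g_l$ with $\deg u\le t$ vanish on the other $Y_l$ and restrict to arbitrary functions on $Y_i$. ∎

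The next proof is a linear version of Freiman's $3/2$ argument; compare [HLX].

**Lemma 3.** *If $Z$ is integral and $t\ge1$, then either $h_Z(2t)\ge\frac32h_Z(t)$, or $Z$ is a $2t$-free closed point.*

*Proof.* Dehomogenize, and let $A$ be the image of $S_t$ in the function field $F$ of $Z$. Put $h=\dim A$. The image of $S_{2t}$ is the span $A^2$ of products. Suppose $\dim A^2<3h/2$.

For nonzero $a,a'\in A$ we have $\dim(aA\cap a'A)>h/2$. So for each $x$ in $E=\{a/a':a,a'\in A,\ a'\neq0\}$, the space $\{u\in A:xu\in A\}$ has dimension $>h/2$.

Given $x,y\in E$, there is thus a nonzero $u\in A$ with $xu,yu\in A$. Hence $x-y\in E$, and $x/y\in E$ if $y\ne0$. So $E$ is a field containing $A$, and $E=F$. Since $\#E<q^{2h}$, the scheme $Z$ is a closed point of degree $<2h$.

If a nonzero functional $\lambda$ on $F$ killed $A^2$, then $A$ would be totally isotropic for the nondegenerate form $\lambda(xy)$. This would force $\dim F\geq2h$. Therefore $A^2=F$. ∎

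Let $\Phi$ be the product of a set of representatives for the nonzero classes in $S_t/I(Z)_t$. Define the open stratum
$$Z^{[t]}=Z\setminus V(\Phi),\qquad\text{where }\deg\Phi\le t\,q^{h_Z(t)}.$$

**Corollary 4.** *Let $L,t\ge1$ be integers. Every closed point $P\in Z^{[t]}$ of degree at most $L\,h_Z(t)$ is $2L^2t$-free.*

*Proof.* We have $h_P(t)=h_Z(t)$. If $P$ is not $2^st$-free, Lemma 3 gives $(3/2)^sh_Z(t)\le h_P(2^st)<\deg P$. This fails for $s=\lceil\log_{3/2}L\rceil$, and for this $s$ we have $2^s\le2L^2$. ∎

## 4. The smaller strata

Say that an integral closed $Z\subset\mathbb P^n$ has *level $e$* if it is an irreducible component of the zero set of $I(Z)_e$. By Bézout's theorem, $\deg Z\le e^n$.

**Lemma 5.** *Let $j\ge1$ and $C=2n(n+1)$. At most $q^{Ch}$ subvarieties $Z$ have level $e$, dimension $j$ and $h_Z(e)=h$.*

*Proof.* We build a chain $\mathbb P^n=Z_0\supset\dots\supset Z_{n-j}=Z$. Given $Z_{i-1}\ne Z$, choose a form $g$ of least degree $a$ vanishing on $Z$ but not on $Z_{i-1}$. Then $1\le a\le e$. Let $Z_i$ be a component of $Z_{i-1}\cap V(g)$ containing $Z$. By minimality of $a$,
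$$h_{Z_{i-1}}(a)\le(n+1)h_{Z_{i-1}}(a-1)=(n+1)h_Z(a-1)\le(n+1)h .$$

At each step there are at most $e$ choices for $a$, at most $q^{(n+1)h}$ for $g$ modulo $I(Z_{i-1})$, and at most $e^n$ for the component. Since $e<h$, each of the at most $n$ steps has at most $q^{2(n+1)h}$ outcomes. ∎

Next we describe an open part of $Z$ by equations of degree $O(e)$. Estimates of this kind go back to Chardin and Philippon [CPh]. We give a direct proof using Frobenius roots, as in [BMS].

**Lemma 6.** *Let $e$ be large in terms of $X$, and let $Z\subset X$ have level $e$ and dimension $j<m$. Then $Z$ has a nonempty open subset*
$$Z^*=V(g_1,\dots,g_{n-j})\setminus V(g_0)$$
*with $1\le\deg g_i\le3n^2e$ for all $i$, and $\deg g_i=O(1)$ for $1\le i\le n-m$.*

*Proof.* Work in a standard affine chart $x_0\ne0$ meeting $Z$. Put $c=n-j$. Let $(\mathcal O,\mathfrak m)$ be the local ring of $\mathbb A^n$ at the generic point of $Z$. Fix polynomials $y_1,\dots,y_c$ generating $\mathfrak m$.

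Let $Q$ be a large power of $q$. Every polynomial $F$ can be written uniquely as $\sum_{0\le\alpha_i<Q}x^\alpha F_\alpha^Q$. Call the $F_\alpha$ its *pieces*; they have degree at most $(\deg F)/Q$. For an ideal $\mathfrak b\subset\mathcal O$, let $\mathfrak b^{[Q]}$ be generated by the $Q$-th powers of its elements. The $x^\alpha$ form a basis of $\mathcal O$ over $\mathcal O^Q$, so
$$F\in\mathfrak b^{[Q]}\iff\text{all pieces of }F\text{ lie in }\mathfrak b.\tag{3}$$

*Step 1: $\mathfrak m$ is generated in degree at most $ce$.* The polynomials of degree at most $e$ vanishing on $Z$ generate an ideal containing $\mathfrak m^a$ for some $a$. Take a longest product $F'$ of such polynomials outside $\mathfrak m^{[Q]}$. It has at most $c(Q-1)$ factors, and $\mathfrak m^aF'\subset\mathfrak m^{[Q]}$.

Multiplying $F'$ by fewer than $a$ of the $y_i$, we get $F\notin\mathfrak m^{[Q]}$ with $y_iF\in\mathfrak m^{[Q]}$ for all $i$. The pieces of the $y_iF$ lie in $\mathfrak m$. They have degree at most $ce$ when $Q$ is large, since $a$ and the $y_i$ do not depend on $Q$.

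Let $\mathfrak b$ be the ideal these pieces generate. Then $y_i^QF\in\mathfrak b^{[Q]}$, so $y_iF_\alpha\in\mathfrak b$ for all $i,\alpha$. Some $F_\alpha$ is a unit by (3). Hence $\mathfrak b=\mathfrak m$.

*Step 2: the equations.* Since $X$ is smooth, we can choose generators $g_1,\dots,g_c$ of $\mathfrak m$ of degree at most $ce$, the first $n-m$ taken from a fixed generating set of $I(X)$. Since $\mathbb F_q$ is perfect, some $c\times c$ Jacobian minor $J$ of the $g_i$ is nonzero on $Z$. The scheme $V(g_1,\dots,g_c)\setminus V(J)$ is smooth of dimension $j$, and one of its components is open in $Z$.

Choose $u$ vanishing on all other components but not on $Z$. The polynomial $u(g_1\cdots g_c)^{Q-1}$ lies in $(g_1^Q,\dots,g_c^Q)$ at the generic point of every other component, but not at that of $Z$. By (3) at these generic points, one of its pieces $v$ vanishes on the other components but not on $Z$. For large $Q$ we have $\deg v\le\sum\deg g_i$.

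Homogenize and take $g_0=x_0Jv$. Its degree is at most $1+2c^2e$. ∎

The following estimate uses the specialization method of Wan and Zhang [WZ].

**Lemma 7.** *Let $W=V(g_1,\dots,g_c)\setminus V(g_0)\subset\mathbb P^n_{\overline{\mathbb F}_q}$, with $1\le\deg g_i=a_i\le a$. Suppose $\dim W\le s=n-c$. Then for $0\le u\le s$,*
$$\dim H_c^{s+u}(W)\ll_na_1\cdots a_c\,a^{s-u}.$$

*Proof.* The scheme $W$ is a local complete intersection, so $\mathbb Q_\ell[s]$ is perverse. By Deligne's weak Lefschetz theorem for perverse sheaves ([Ka1, Appendix]; see also [WZ]), the Gysin map
$$H_c^{s+u-2}(W\cap L)(-1)\to H_c^{s+u}(W)$$
is surjective for $u\ge1$ and a general hyperplane $L$. Slicing $u$ times reduces us to $u=0$.

Join $(g_i)$ by a line to a general tuple of forms of the same degrees. This gives an affine morphism $\pi:\mathcal W\to T$ with fibre $W$ at $0$, where $T\subset\mathbb A^1$ is open. Shrinking $T$, we may assume that for $t\ne0$ both $V(g_1(t),\dots,g_c(t))$ and $V(g_0(t),\dots,g_c(t))$ are smooth of the expected dimension.

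Then $\mathcal W$ is a local complete intersection of dimension $s+1$. By Artin's theorem [BBD, §4.1], $R\pi_!\mathbb Q_\ell[s+1]$ lies in ${}^pD^{\ge0}(T)$. So $R^s\pi_!\mathbb Q_\ell$ has no sections with finite support. Thus $\dim H^s_c(W)\le\dim H_c^s(\mathcal W_t)$ for general $t$.

A smooth complete intersection of multidegree $(a_1,\dots,a_c)$ has Euler characteristic
$$a_1\cdots a_c\,[z^s]\frac{(1+z)^{n+1}}{\prod(1+a_iz)}\ll_na_1\cdots a_c\,a^s ,$$
and its Betti numbers outside the middle degree are at most $1$. The same bound holds for its section by $g_0(t)$. Excision finishes the proof. ∎

Finally we need an arithmetic substitute for Turán's power sum inequalities.

**Lemma 8.** *Let $\alpha_1,\dots,\alpha_M$ be distinct algebraic integers forming a Galois-stable set, with $|\alpha_i|\ge\rho>0$. Let $s_k=\sum c_i\alpha_i^k$ with $c_i\in\mathbb Z\setminus\{0\}$. Then for every $k_0\ge0$,*
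$$\max_{k_0\le k\le k_0+2M}|s_k|\ge\rho^{k_0}/\sqrt M.$$

*Proof.* We have
$$\det(s_{k_0+i+l})_{0\le i,l<M}=\prod_ic_i\alpha_i^{k_0}\prod_{i<l}(\alpha_i-\alpha_l)^2 .$$
The last product is a nonzero integer, so the determinant has absolute value at least $\rho^{k_0M}$. Apply Hadamard's inequality. ∎

## 5. A Lefschetz theorem on all strata at once

Given $f\in S_d$, call a constructible set $A\subset X$ *good* if
$$D_k(A)=O_{A,f}(q^{k(w-1)/2})\quad\text{as }k\to\infty .$$
If $A$ is locally closed, the trace formula gives
$$D_k(A)=\sum_\alpha c_\alpha\alpha^k\tag{4}$$
with distinct $\alpha$ and nonzero integers $c_\alpha$. Each $\alpha$ is an eigenvalue on $H_c^*(A\cap V(f))$, or $q^{-1}$ times an eigenvalue on $H^*_c(A)$. The sum $\sum|c_\alpha|$ is at most the total dimension of these two spaces.

Call $\alpha$ *large* if $|\alpha|\ge q^{w/2}$. By (D), the other $\alpha$ satisfy $|\alpha|\le q^{(w-1)/2}$. Considering the poles of $\sum D_k(A)z^k$, we see that $A$ is good exactly when no large $\alpha$ occurs.

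Put $K=8(n+2)$.

**Lemma 9.** *Let $Z\subset X$ be integral. Let $W\subset Z$ be defined as in (K) by $O(1)$ forms of degree at most $d$. Put $H=h_Z(t)$, and suppose $1\le t\le d\le q^H$. If $W\setminus Z^{[t]}$ is good, then, uniformly,*
$$D_k(W\setminus Z^{[t]})\ll q^{k(w/2-1/4)}\qquad(k\ge KH).$$

*Proof.* This set is $W\cap V(\Phi)$. It and its intersection with $V(f)$ are defined by $O(1)$ forms of degree at most $q^{2H}$. By (K), $\sum|c_\alpha|\ll q^{2(n+1)H}\le q^{k/4}$. ∎

Let $\mathcal B_e$ be the Boolean algebra of subsets of $X$ generated by the zero sets of forms of degree at most $e$. For integer $e$, forms of degree exactly $e$ suffice, since $V(g)=\bigcap_iV(x_i^ag)$.

**Theorem F.** *There is $\epsilon>0$ such that, for all but a proportion $O(q^{-\epsilon d})$ of $f\in S_d$, every $A\in\mathcal B_{\epsilon d}$ with $\dim A<m$ is good.*

*Proof.* We prove the statement for $\dim A\le j$ by induction on $j\le w$. Finite sets are always good because $w\ge1$. So let $1\le j\le w$, and assume the statement for $j-1$ with constant $\epsilon'$.

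**Step 1: parameters.** Put
$$t=\big\lfloor d\min(\epsilon',1/(20K^2))\big\rfloor,\qquad e=\lfloor\epsilon d\rfloor,$$
with $\epsilon$ small enough that $3n^2e\le t$. Let $Z\subset X$ have level $e$ and dimension $j$. Fix $Z^*\in\mathcal B_t$ as in Lemma 6, and put $H=h_Z(t)\ge t^j/j!$.

If $\epsilon$ is small enough, then for every such $Z$:

(a) $H\ge(C+1)h_Z(e)$.

(b) If $Z\not\subset V(f)$, the number $M$ of large $\alpha$ in (4) for $A=Z^*$ is at most $H$.

Part (a) follows by iterating Lemma 3. For (b), by (D) a large $\alpha$ comes from $H^i_c(Z^*\cap V(f))$ with $i\ge w$, or from $H_c^i(Z^*)$ with $i\ge w+2$.

Apply Lemma 7 with $a=d$. In the first case $s=j-1$ and $u\ge m-j$. In the second, $s=j$ and $u\ge m-j+1$. The groups with $u>s$ vanish. Therefore
$$M\ll e^{m-j}\,d\cdot d^{\,j-1-(m-j)}=(e/d)^{m-j}d^j\le\epsilon d^j .$$
The implied constant is independent of $\epsilon$, so (b) holds for small $\epsilon$.

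**Step 2: a union bound.** Call $f$ *exceptional for $Z$* if $Z\subset V(f)$, or if
$$|D_k(Z^*\cap Z^{[t]})|>q^{k(w/2-1/4)}\quad\text{for some }KH\le k\le2KH .$$
The first event has probability $q^{-h_Z(d)}\le q^{-H}$.

By Corollary 4, the closed points involved in the second event are $8K^2t$-free. By Lemma 2, the union of any two is $d$-free. So $D_k(Z^*\cap Z^{[t]})$ has the same second moment as in the model. By Lemma 1, this is $O(k^4d^{2n}q^{k(w-1)})$. Chebyshev's inequality bounds the probability of the second event by
$$O\Big(\sum_{k\ge KH}k^4d^{2n}q^{-k/2}\Big)\le q^{-H},$$
since $H\gg d$.

We have $h_Z(e)>e$. By (a) and Lemma 5, the probability that $f$ is exceptional for some $Z$ is at most
$$\sum_{h>e}q^{Ch}\cdot2q^{-(C+1)h}\ll q^{-e}.$$
From now on, assume that $f$ is exceptional for no $Z$ and satisfies the conclusion for $j-1$.

**Step 3: every $Z^*$ is good.** The set $Z^*\setminus Z^{[t]}$ lies in $\mathcal B_t$ and has dimension less than $j$, so it is good. Lemma 9 and Step 2 give
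$$D_k(Z^*)\ll q^{k(w/2-1/4)}\qquad(KH\le k\le2KH).$$
By (K), the terms of (4) that are not large contribute $O(d^{n+1}q^{k(w-1)/2})$. Hence the sum $s_k$ of the large terms satisfies
$$s_k\ll q^{k(w/2-1/4)}\qquad(KH\le k\le2KH).\tag{5}$$

Suppose $M\ge1$. The numbers $q\alpha$, for $\alpha$ large, are algebraic integers. They form a Galois-stable set, by (D) and the rationality of the $D_k(Z^*)$. Apply Lemma 8 to them with $\rho=q^{w/2+1}$ and $k_0=KH$.

Since $M\le H$, we obtain $k\in[KH,KH+2H]$ with
$$|s_k|\ge q^{kw/2-(w+2)H}/\sqrt H\ge q^{kw/2-(w+3)H}\ge q^{k(w/2-1/8)} .$$
This contradicts (5) for large $d$, uniformly in $Z$ and $f$. So $M=0$.

**Step 4: arbitrary sets.** Let $A\in\mathcal B_e$ have dimension $j$. Let $Z_1,\dots,Z_l$ be the $j$-dimensional components of its closure.

Each $Z_i$ has level $e$. To see this, consider the points at which the vanishing forms of degree $e$ are exactly those in $I(Z_i)_e$. They form an atom of $\mathcal B_e$, which is open in $V(I(Z_i)_e)$. This atom contains the generic point of $Z_i$, so it lies in $A$. Thus every component of $V(I(Z_i)_e)$ containing $Z_i$ has dimension at most $j$, and so equals $Z_i$.

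Now $\mathbf 1_A-\sum_i\mathbf 1_{Z_i^*}$ is an integer combination of indicator functions of sets in $\mathcal B_t$ of dimension less than $j$. These sets are good, and $D_k$ is additive. So $A$ is good. ∎

## 6. The sieve: proof of Theorem E

Call a quantity *negligible* if it is $O(q^{-\delta d})$ for some $\delta=\delta(X,r)>0$. Multiplication by $d^{O(1)}$ preserves this property. Put
$$R=\lfloor d/(10r(m+1))\rfloor .$$
In this section, expectations refer either to uniform $f\in S_d$ or to the unconditioned model.

**Step 1: removing the smaller strata.** For $k\le R$, put $U_k=X$. For $R<k\le c_rd^m$, let $t$ be the largest integer with $Kh_X(t)\le k$, and put $U_k=X^{[t]}$. With $H=h_X(t)$ we have
$$KH\le k<K(n+1)H,\qquad1\le t\le(m!\,c_r)^{1/m}d .$$
In particular $H\gg d$. Choose $c_r$ small enough that $t\le\epsilon d$ and $2K^2(n+1)^2t\le R$. By Corollary 4 for $k>R$, and by [Po, Lemma 2.1] for $k\le R$,
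$$\text{every closed point of }U_k\text{ of degree at most }k\text{ is }R\text{-free.}\tag{6}$$

Put $N_k'=q^{-kw/2}D_k(U_k)$. If $f$ satisfies the conclusion of Theorem F, then $N_k-N_k'$ is negligible, by Lemma 9.

For $k>R$, the set $X\setminus U_k$ has pure dimension $w$ and degree $O(q^{2H})=O(q^{k/4})$. So in the model, Lemma 1 shows that $\|N_k-N'_k\|_p$ is negligible for each fixed $p$. It also gives $\|N_k\|_p,\|N'_k\|_p\ll k^2$.

**Step 2: a truncated sieve weight.** For a set $S$ of closed points, write $\deg S=\sum_{P\in S}\deg P$. Define
$$\Lambda=\sum_{S\subset\Sigma,\ \deg S\le R}(-1)^{\#S}.$$
If $\deg\Sigma\le R$, then $\Lambda=\mathbf 1_{\Sigma=\emptyset}$. In the model,
$$\mathbb E|\Lambda|^p\le\mathbb E\,2^{p\#\Sigma}\le\prod_P\big(1+2^pq^{-(m+1)\deg P}\big)=O_p(1),$$
and
$$\Pr(\deg\Sigma>R)\le\sum_{R<\deg S<\infty}q^{-(m+1)\deg S}\le q^{-R/2}\zeta_X(m+\tfrac12).\tag{7}$$

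For forms, $\Pr(\deg\Sigma>R)$ is also negligible. By (P), we may assume that all points of $\Sigma$ have degree at most $R$. Then $\Sigma$ has a subset $S$ with $R<\deg S\le2R$. The first-order neighbourhood of $S$ in $X$ has length at most $2(m+1)R\le d$. So $\Pr(S\subset\Sigma)=q^{-(m+1)\deg S}$, and the sum in (7) applies.

**Step 3: exact agreement.** Put $\Pi=\prod_{i\le s}N_{k_i}$ and $\Pi'=\prod_{i\le s}N'_{k_i}$. Expand $\Lambda\Pi'$ and $(\Lambda\Pi')^2$. Each term depends only on the jets along a set $S$ with $\deg S\le2R$, and on the values at no more than $2r$ further points as in (6).

By Lemma 2, the union of these points and the first-order neighbourhood of $S$ is $d$-free, because
$$(2r+1)(2(m+1)R+1)\le d .$$
Hence $\mathbb E[\Lambda\Pi']$ and $\mathbb E[(\Lambda\Pi')^2]$ are exactly the same for forms as in the model. By Hölder's inequality in the model, the second is at most $d^{O(1)}$.

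**Step 4: comparison.** Let $\mathcal E$ be the event $\deg\Sigma\le R$. For forms, we also require the conclusion of Theorem F. In both settings the complement of $\mathcal E$ has negligible probability. Up to negligible errors,
$$\mathbb E[\mathbf 1_{\Sigma=\emptyset}\Pi]\approx\mathbb E[\mathbf 1_{\mathcal E}\mathbf 1_{\Sigma=\emptyset}\Pi]\approx\mathbb E[\mathbf 1_{\mathcal E}\mathbf 1_{\Sigma=\emptyset}\Pi']=\mathbb E[\mathbf 1_{\mathcal E}\Lambda\Pi']\approx\mathbb E[\Lambda\Pi'].$$

For forms, the first two approximations use Step 1 and the bound $|N_k|\le b+O(1)$ on $\mathcal U_d$, which follows from (1). In the model they use Step 1 and Hölder's inequality. In both settings the last approximation follows from Cauchy–Schwarz and Step 3.

By Step 3, $\mathbb E[\mathbf 1_{\Sigma=\emptyset}\Pi]$ therefore agrees in the two settings up to a negligible error. The case $s=0$ shows that $\#\mathcal U_d/\#S_d-\zeta_X(m+1)^{-1}$ is negligible. Dividing, and expanding with (1), proves Theorem E. ∎

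## 7. Proofs of Theorems A–D

### Traces in the conditioned model

Under $\mathbb E^*$, the jets are independent and uniform among nonzero jets. Let $B_a$ count the points $P$ of degree $a$ with $\xi_P(P)=0$. The $B_a$ are independent and binomial, with parameters
$$\pi_a=\frac{q^{am}}a\big(1+O(q^{-a/2})\big),\qquad p_a=\frac{q^{am}-1}{q^{a(m+1)}-1}=q^{-a}+O(q^{-a(m+1)}).$$
Put $G_k=(-1)^w\sqrt k\,q^{-kw/2}(B_k-\pi_kp_k)$. The $G_k$ are independent and centred, with variance $1+O(q^{-k/2})$. By (2), each moment of $G_k$ is bounded uniformly in $k$.

We have $N_k=q^{-kw/2}\sum_{a\mid k}a(B_a-\pi_aq^{-k})$. The mean of the term indexed by $a$ is:

- $O(q^{-k})$ for $a=k$;
- $1+O(q^{-k/4})$ for $a=k/2$;
- $O(q^{-k/6})$ for $a\le k/3$.

By (2), each term with $a\le k/2$ differs from its mean by $O(kq^{-k/4})$ in $L^p$. Therefore
$$T_k=\sqrt k\,G_k+(-1)^w\mathbf 1_{2\mid k}+O_{L^p}(q^{-k/7}).\tag{8}$$

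Fix $r$ and put $J=\lfloor c_rd^m\rfloor\asymp b$. For bounded real coefficients $x_1,\dots,x_J$, let $L(x)=\sum x_kT_k$. By Theorem E, joint moments of order at most $r$ of such sums over $\mathcal U_d$ differ negligibly from those under $\mathbb E^*$. By (8),
$$L(x)=\sum_kx_k\sqrt k\,G_k+(-1)^w\sum_{2\mid k}x_k+O_{L^p}(\max|x_k|).\tag{9}$$
By independence, a joint cumulant of order $s\ge2$ of the sums $\sum_kx^{(i)}_k\sqrt k\,G_k$ is
$$O\Big(\sum_kk^{s/2}\,|x_k^{(1)}\cdots x_k^{(s)}|\Big).\tag{10}$$
In particular, for even $r$,
$$x_k=O(1/b)\text{ for all }k\quad\Longrightarrow\quad\langle L(x)^r\rangle=O(1).\tag{11}$$

### Proof of Theorem A

We use positivity, as in Brumer's bound for average ranks [Br]. We may take $r$ even. The Fejér kernel is nonnegative, so
$$0\le\mu_\theta\le\frac1J\sum_{|k|<J}\Big(1-\frac{|k|}J\Big)\cos(2\pi k\theta)\,T_k=\frac bJ+L(x),$$
with $x_k=O(1/b)$ uniformly in $\theta$. Now apply (11).

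If $m=3$, the cycle class map embeds $\mathrm{NS}(X_f)\otimes\mathbb Q_\ell$ in the Frobenius invariants of $H^2(X_f)(1)$. So the Picard number over $\mathbb F_q$ is at most $b_2(X)+\mu_0(f)$. ∎

### Proof of Theorem B

Take $\sigma_r=\min(1/r,\,c_r/(2\deg X))$. By Poisson summation, $W_\phi=\hat\phi(0)+L(x)$ with $x_k=2\hat\phi(k/b)/b$.

In (9), the error tends to zero and
$$\sum_{2\mid k}x_k\to\int_0^\infty\hat\phi(u)\,du=\phi(0)/2.$$
The covariances tend to $4\int_0^\infty u\,\hat\phi_i(u)\hat\phi_j(u)\,du$. By (10), cumulants of order $s\ge3$ are $O(b^{1-s/2})$. This proves part 1.

For part 2, write
$$\frac1b\sum_{i\ne j}\phi_b(\theta_i-\theta_j)=\hat\phi(0)-\phi_b(0)+\frac2{b^2}\sum_{k\ge1}\hat\phi(k/b)\,T_k^2 .$$
By (8), $T_k^2=kG_k^2+O_{L^2}(\sqrt k)$ in the conditioned model. The $G_k^2$ are independent with bounded variance. So the right side converges in $L^2$ to
$$\hat\phi(0)-\phi(0)+\int|u|\hat\phi(u)\,du,$$
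which equals the stated integral. Theorem E with $r=4$ transfers this convergence to $\mathcal U_d$. ∎

### Proof of Theorem C

As in [FR], we use the Beurling–Selberg polynomials. Fix an even $r$. There are even trigonometric polynomials $I^-\le\mathbf 1_{[-\beta/2,\beta/2]}\le I^+$ of degree at most $J$, whose Fourier coefficients are within $1/(J+1)$ of those of the indicator function.

Summing over the $\theta_j$ and applying (11) gives
$$\big\langle(\mathcal N-b\beta-L(x))^r\big\rangle=O(1),\qquad x_k=\frac{2\sin\pi k\beta}{\pi k}.$$
Partial summation gives
$$\sum_{k\le J,\ 2\mid k}x_k=O(1),\qquad\sum_{k\le J}kx_k^2=\frac2{\pi^2}\log(b\beta)+O(1).$$

So the main sum in (9) has variance $2\pi^{-2}\log(b\beta)+O(1)$, and the other terms are bounded in $L^p$. By (10), its higher cumulants are $O(1)$. Hence the moments of order at most $r$ of the normalized count tend to the Gaussian moments. Since $r$ is arbitrary, the theorem follows. ∎

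### Proof of Theorem D

Apply Theorem F to $X=\mathbb P^{N+1}$, so that $w=N$, and to a hyperplane $A=\mathbb P^N$. A uniform form on $X$ restricts to a uniform form on $A$. Apply also (P) to $\mathbb P^N$ with $R=d$.

Outside a proportion $O(q^{-\delta d})$, the hypersurface $Y\subset\mathbb P^N$ then has finite singular locus and satisfies
$$\#Y(\mathbb F_{q^k})=1+q^k+\dots+q^{k(N-1)}+O_Y(q^{k(N-1)/2}).\tag{12}$$

Since the singularities are isolated, $H^i(Y)$ equals the intersection cohomology $IH^i(Y)$ for $i>\dim Y=N-1$. It is therefore pure of weight $i$, by Gabber's theorem [BBD, §§5.3–5.4].

Together with (D), this shows that for $i\ge N$, eigenvalues of absolute value $q^{i/2}$ occur only in $H^i(Y)$. They cannot cancel in the trace formula. By (12), for $N\le i\le2N-2$ the space $H^i(Y)$ has dimension $1$ if $i$ is even and $0$ if $i$ is odd. So $Y$ has no defect. ∎
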